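\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ut}{\tilde U}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathsf{f}}
\DeclareMathOperator{\sech}{sech}

\title[Composite planar shocks in the whole space]{Stability and instability of composite weak planar shocks for general viscous systems in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

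\begin{abstract}
We study the superposition of a weak planar viscous $1$-shock and a weak planar viscous $n$-shock in $\R^d$, $d\ge2$, with no periodicity in the transverse variables. For a general hyperbolic--parabolic system with a convex entropy, we prove that this wave is asymptotically stable under small $L^1\cap H^m$ perturbations, provided the two characteristic speeds satisfy M\'etivier's strict convexity condition. We then show that the statement is false without that condition, which plays no role in the periodic theory. We construct a $2\times2$ system with Laplacian viscosity and pairs of arbitrarily weak shocks such that each shock is asymptotically stable in $\R^d$, the two move apart, and yet a generic localized perturbation of their superposition does not converge, even up to curved shifts of the fronts.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Consider the $n\times n$ system
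\begin{equation}\label{sys}
\p_tU+\sum_{j=1}^d\p_jf_j(U)=\sum_{j,k=1}^d\p_j\bigl(B_{jk}(U)\p_k\eta'(U)\bigr),\qquad x=(x_1,y)\in\R\times\R^{d-1},
\end{equation}
with smooth coefficients, near a state $U_*\in\R^n$. Write $A_j=f_j'$ and $H=(\eta'')^{-1}$. Our structural hypotheses are the following.
\begin{itemize}
\item[(H1)] $\eta''$ is positive definite and each $\eta''A_j$ is symmetric.
\item[(H2)] $B_{jk}=\operatorname{diag}(0,\hat B_{jk})$ in a splitting $V=(V^{\mathrm I},V^\II)$ of $\R^n$. At $U_*$ and for every $\xi\ne0$, the matrix $\sum\xi_j\xi_k\hat B_{jk}$ has positive definite symmetric part, and no eigenvector $r$ of $\sum\xi_jA_j$ satisfies $(\eta''r)^\II=0$.
\item[(H3)] The smallest and largest eigenvalues $\lambda_1<\lambda_n$ of $A_1(U_*)$ are simple and genuinely nonlinear. We orient their unit eigenvectors so that $\lambda_i'\cdot r_i<0$.
\end{itemize}
The zero block in (H2) may be absent, so the strictly parabolic systems of Meng \cite{Meng} are included. This paper is about the role of one further condition.
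\begin{itemize}
\item[(M)] For $i\in\{1,n\}$ and $\xi'=(\xi_2,\dots,\xi_d)\neq0$, the vector $r_i$ is not an eigenvector of $\sum_{j\ge2}\xi_jA_j(U_*)$.
\end{itemize}
By second-order perturbation theory, (M) says that the extreme eigenvalues of $A_1+\sum_{j\ge2}\xi_jA_j$ have definite Hessians at $\xi'=0$. M\'etivier \cite{Met} introduced it in the inviscid theory of weak shocks. It holds in gas dynamics, where these eigenvalues are $u\cdot\xi\pm c|\xi|$ with $\xi=(1,\xi')$.

\smallskip\noindent
\textbf{Weak shocks and their superposition.}
Let $i\in\{1,n\}$. A \emph{weak viscous $i$-shock} of strength $\delta_i\le\delta_0$ is a traveling wave $S_i(x_1-\sigma_it)$ of \eqref{sys} with $|S_i-U_*|\le\delta_0$ such that, with $\rho_i=|S_i'|$,
\begin{equation}\label{prof}
\begin{gathered}
|\sigma_i-\lambda_i|\le C_0\delta_0,\qquad |S_i'-\rho_ir_i|\le C_0\delta_0\rho_i,\\
\rho_i(z)\le C_0\delta_i^2e^{-c_0\delta_i|z|},\qquad |S_i^{(k)}|\le C_k\rho_i\quad(k\ge2).
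\end{gathered}
\end{equation}
The constants $c_0,C_k$ are fixed once and for all. These are the usual properties of profiles of small Lax shocks; see \cite{MP} and \cite[Section 2]{KMV} for positive definite viscosity, and \cite{MZ} for degenerate viscosity. Suppose that $S_1(+\infty)=S_n(-\infty)=U_m$. For $\ell\ge0$, the composite wave is
\begin{equation}\label{comp}
\ut(t,x_1)=S_1(x_1-\sigma_1t+\ell)+S_n(x_1-\sigma_nt-\ell)-U_m .
\end{equation}
We measure the interaction of the two shocks by
\[
\ee=\delta_{\max}\,\delta_{\min}^{-1/2}e^{-c_0\delta_{\min}\ell},
\]
where $\delta_{\max},\delta_{\min}$ are the larger and the smaller of $\delta_1,\delta_n$. This number is small for all $\ell$ when the strengths are small and comparable, and for any strengths when $\ell$ is large. A single shock is allowed as well, with $\ee=0$.

\smallskip\noindent
\textbf{Periodic results.}
Kang--Vasseur--Wang \cite{KVW} showed that $a$-contraction with shifts can handle composite waves in one dimension. On $\R\times\mathbb T^2$, the method was applied to the Navier--Stokes equations by Wang--Wang \cite{WW} for one shock and by Kang--Lee \cite{KL} for two. Meng \cite{Meng} treated a $1$-shock followed by an $n$-shock or an $n$-rarefaction for general strictly parabolic systems on $\R\times\mathbb T^{d-1}$, without assuming (M). That proof controls transverse variations of the fronts by the Poincar\'e inequality of the torus, which has no counterpart in $\R^d$.

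\smallskip\noindent
\textbf{Whole-space results.}
The results known to us concern a single shock. Goodman \cite{Go2} treated scalar equations. For systems, spectral conditions imply nonlinear stability \cite{Zum}, and such conditions were studied for weak shocks of parabolic systems under (M) in \cite{FS,PZ}. Recently Huang--Xu \cite{HX} proved the stability of one weak Navier--Stokes--Fourier shock in $\R^3$ by constructing a suitable scalar product on $\dot H^{-1}$; see also \cite{NS}.

\smallskip\noindent
\textbf{Results of the paper.}
We ask whether periodicity can be removed for the composite wave \eqref{comp}. Under (M) it can. Throughout, $m=d+5$.

\begin{theo}\label{thmA}
Let $d\ge2$ and assume \textup{(H1)--(H3)} and \textup{(M)}. There are $\delta_0,\ep_0,C>0$ with the following property. If $\ut$ is as in \eqref{comp} and
\[
\ep:=\|\phi_0\|_{L^1(\R^d)}+\|\phi_0\|_{H^m(\R^d)}+\ee\le\ep_0,
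\]
then the solution of \eqref{sys} with $U(0)=\ut(0)+\phi_0$ is global,
\[
\sup_{t\ge0}\|U-\ut\|^2_{W^{1,\infty}(\R^d)}+\int_0^\infty\|U-\ut\|_{W^{1,\infty}(\R^d)}^2\,dt\le C\ep^2,
\]
and $\|U(t)-\ut(t)\|_{L^\infty(\R^d)}\to0$ as $t\to\infty$.
\end{theo}

There is no zero mass condition and no shift, and $\ep_0$ does not depend on the shock strengths.

Without (M), one might still expect two weak shocks that move apart to be stable together whenever each is stable alone. This is false. Let $\fB$ be the Banach space with norm $\|\phi\|_{L^1(\R^d)}+\|\langle x_1\rangle\phi\|_{H^m(\R^d)}$, and let
\[
\dd(U)=\|\nabla_yU\|_{L^\infty}+\sup_y\inf_{X_1,X_n\in\R}\sup_{x_1}\bigl|U(x_1,y)-S_1(x_1-X_1)-S_n(x_1-X_n)+U_m\bigr|.
\]
This distance tolerates arbitrarily large displacements of the fronts, as long as they vary slowly in $y$.

\begin{theo}\label{thmB}
Let $d\ge2$. There is a $2\times2$ system
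\[
\p_tU+\p_1f_1(U)+\p_2f_2(U)=\Delta U
\]
with smooth, globally Lipschitz fluxes, entropy $|U|^2/2$, and $f_1$ strictly hyperbolic and genuinely nonlinear, which has a sequence of exact solutions $\ut$ of the form \eqref{comp}, with $\ell=0$ and $\delta_1=\delta_2$, tending uniformly to $U_*=0$. Each of them has the following properties.
\begin{itemize}
\item[(a)] Both shocks are asymptotically stable. If $\phi_0$ is small in $\fB$, the solution with data $S_i+\phi_0$ stays uniformly close to $S_i(x_1-\sigma_it)$ and converges to it uniformly.
\item[(b)] Their superposition is unstable. There is $\ep>0$ such that, for all $\phi_0$ in a dense $G_\delta$ subset of $\fB$, the solution with data $\ut(0)+\phi_0$ satisfies
\[
\limsup_{t\to\infty}\dd(U(t))\ge\ep .
\]
\end{itemize}
\end{theo}

\noindent\textit{Remark.}
The system in Theorem \ref{thmB} meets all the structural hypotheses of \cite{Meng}. Hence the theorem of \cite{Meng} has no whole-space version with a bound on the strengths that is locally uniform in the end states. Theorem \ref{thmB} shows that (M) cannot be deleted from Theorem \ref{thmA}; it does not say that every system violating (M) is unstable. We do not treat the shock--rarefaction pattern of \cite{Meng}, and we do not prove decay rates.

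\smallskip\noindent
\textbf{Structure of the paper.}
Section \ref{sec2} contains auxiliary estimates and the construction of the example. Section \ref{sec3} reduces the two theorems to three propositions, which are proved in Sections \ref{sec4}, \ref{sec5} and the appendix.

\smallskip\noindent
\textbf{The method.}
Like \cite{HX}, the proof of Theorem \ref{thmA} works at the level of $\dot H^{-1}$, the natural setting for Goodman's antiderivative estimate \cite{Go1} in several dimensions. To reach general systems, we estimate the gradient of a solution of the \emph{adjoint} equation, as Tadmor \cite{Tad} did for scalar laws. Compression controls one component of this gradient. A monotone weight, as in \cite{Go1,Meng}, controls the components in the other characteristic directions. Condition (M) recovers the rest from the equation itself, in the spirit of the dissipative integrals of \cite{BT}. In the nonlinear step we compare the solution with its own transverse translates. This covers $d=2$, where $L^1\cap L^2\not\subset\dot H^{-1}$.

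In the example, a corrugation $X(t,y)$ of one front emits a wave proportional to $\p_2X$. A wave emitted at time $t$ overtakes the other front at time $qt$, with $q>1$, and displaces it by its mass. For mirror-symmetric solutions, and apart from transverse diffusion, this suggests the pantograph equation
\begin{equation}\label{panto}
X(t)=X(0)-\gamma\int_0^{t/q}\p_2X(t')\,dt' .
\end{equation}
At transverse wavelength $L$, diffusion takes a time $L^2$ to act. On that time scale each crossing multiplies the corrugation by about $\gamma L$. Amplification by repeated reflection is known for strong shocks in one dimension \cite{Sch} and for linear problems in a strip \cite{KOP}. Here the factor $L$ overcomes any weakness of the shocks and of the coupling. We use \eqref{panto} only as a guide. The proof combines an $a$-contraction estimate, which loses exactly one factor $\gamma L$ per crossing, with a matching lower bound.

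\smallskip\noindent
\textbf{Notation.}
We write $\|\cdot\|$ for the $L^2$ norm in the space variables on which a function depends, and $H^m_{ul}$ for the uniformly local Sobolev space. A star denotes evaluation at $U_*$. We set $b_{jk}=B_{jk}\eta''$ and $s=\lfloor d/2\rfloor+2$, so that $H^s\subset W^{1,\infty}$ and $H^m_{ul}\subset W^{s+2,\infty}$.

\section{Preliminaries}\label{sec2}
\subsection{The superposition wave}
The function $\ut$ solves \eqref{sys} with an extra term $\p_1E$ on the right, where
\[
E=f_1(\ut)-f_1(S_1)-f_1(S_n)+f_1(U_m)-b_{11}(\ut)\p_1\ut+b_{11}(S_1)S_1'+b_{11}(S_n)S_n'.
\]
Let $z_1,z_n$ be the arguments of $S_1,S_n$ in \eqref{comp}. By \eqref{prof}, $E$ and its derivatives are bounded by $C\delta_1\delta_n\exp(-c_0\delta_{\min}(z_1^++z_n^-))$. Moreover $z_1^++z_n^-$ is at least $|z_1|$, and at least $z_1-z_n=2\ell+(\sigma_n-\sigma_1)t$. Therefore
\begin{equation}\label{Ebound}
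\|E\|_{L^1(0,\infty;L^2(\R))}+\|E\|_{L^2(0,\infty;H^{s+1}(\R))}\le C\ee .
\end{equation}

\subsection{Damping of derivatives}
Under (H1)--(H2), the theorem of Shizuta--Kawashima \cite{SK} provides bounded matrices $K(\xi)$, $|\xi|=1$, such that $KH_*$ is skew and $K\sum\xi_j(A_jH)_*V\cdot V\ge c|V|^2-C|V^\II|^2$. Pairing the Fourier transformed equation with $K$ gives a quadratic form $\cK$ with $|\cK(V)|\le C\|V\|\|\nabla V\|$ such that
\begin{equation}\label{kaw}
\frac{d}{dt}\cK(V)+c\|\nabla V\|^2\le C\|\nabla V^\II\|^2+C\Bigl\|H_*V_t+\sum_j(A_jH)_*\p_jV\Bigr\|^2 .
\end{equation}
We use the standard local theory in $H^m$ \cite{Kaw,Ser}, in which a solution continues as long as it stays near $U_*$ in $H^m_{ul}$. The next lemma is a variant of the damping estimates of \cite{Kaw,MZ}.

\begin{lemm}\label{damp}
There is $\ep_1>0$ such that the following holds for small $\delta_0$, with $C$ independent of $T$. Let $U$ solve \eqref{sys} on $[0,T]$ with $\|U-U_*\|_{H^m_{ul}}\le\ep_1$.
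\begin{itemize}
\item[(i)] $\sup_t\|U-U_*\|_{H^m_{ul}}\le C\|U(0)-U_*\|_{H^m_{ul}}+C\sup_t\|U-U_*\|_{L^\infty}$.
\item[(ii)] If $U'$ is another such solution and $D=U-U'$, then
\[
\sup_t\|D\|_{H^s}+\|D\|_{L^2H^s}\le C\|D(0)\|_{H^s}+C\|D\|_{L^2H^{-2}} .
\]
For planar $U$ and $U'=\ut$ the same holds, with norms on $\R$ and with $C\ee$ added on the right.
\end{itemize}
\end{lemm}
\begin{proof}
In case (i) take $U'=U_*$, $k=m$ and $\varpi=e^{-\mu\langle x-x_0\rangle}$ with $\mu$ small. In case (ii) take $k=s$, $\varpi=1$ and $\mu=0$. Put $\|V\|_k^2=\sum_{|\alpha|\le k}\|\varpi\p^\alpha V\|^2$. The difference $V=\eta'(U)-\eta'(U')$ solves
\[
H(U)V_t+\sum(A_jH)(U)\p_jV-\sum\p_j\bigl(B_{jl}(U)\p_lV\bigr)=\Gamma_0V+\sum\p_j(\Gamma_jV)-\p_1E,
\]
where $E$ is present only if $U'=\ut$. The matrices $\Gamma_j$ vanish in case (i) and are $O(\ep_1)$ in $W^{s,\infty}$ in case (ii). For $j\ge1$ their range lies in the second block. In particular $\|V_t\|_{k-1}\le C(\|V\|_k+\|\nabla V^\II\|_k+\|E\|_k)$.

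Apply $\p^\alpha$, $|\alpha|\le k$, and multiply by $\varpi^2\p^\alpha V$. By Moser's inequality on unit balls, the commutators of $\p^\alpha$ with the coefficients are bounded by $C\ep_1(\|V\|_k+\|\nabla V^\II\|_k+\|E\|_k)$. The terms containing $B_{jl}$ or $\Gamma_j$, $j\ge1$, lie in the second block, and we integrate them by parts once. Since $H$ and $A_jH$ are symmetric, G\aa rding's inequality gives
\begin{multline*}
\frac d{dt}\sum_\alpha\int\varpi^2H\p^\alpha V\cdot\p^\alpha V+c\|\nabla V^\II\|_k^2\\
\le C(\ep_1+\mu)\|V\|_k^2+C\|E\|_{k+1}\bigl(\|V\|_k+\|E\|_{k+1}\bigr).
\end{multline*}
Add a small multiple of \eqref{kaw} for $\varpi\p^\alpha V$, $|\alpha|\le k-1$. For small $\ep_1,\mu$ we obtain a functional $\mathcal F\simeq\|V\|_k^2$ with
\[
\mathcal F'+c\mathcal F\le C\|V\|_0^2+C\|E\|_{k+1}^2 .
\]
Gronwall's inequality and a supremum over $x_0$ give (i). For (ii), note that $V$ and $D$ have equivalent $L^2$ and $H^s$ norms. Integrate in time, and use \eqref{Ebound} and $\|D\|\le\kappa\|D\|_{H^s}+C_\kappa\|D\|_{H^{-2}}$ with $\kappa$ small.
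\end{proof}

\subsection{Construction of the example}\label{example}
Fix a smooth function $b$ with $b=0$ on $(-\infty,\frac13]$ and $b=1$ on $[\frac23,\infty)$. When discussing the example we write $x=x_1$ and $\p=\p_2$. For $\Lambda\ge2$ and $0<\gamma\le1$, the model system is
\begin{equation}\label{model}
\begin{aligned}
u_t+\p_x\bigl(-\Lambda u+\tfrac12u^2\bigr)+\gamma\p\bigl(b(v)+vb'(u)\bigr)&=\Delta u,\\
v_t+\p_x\bigl(\Lambda v-\tfrac12v^2\bigr)+\gamma\p\bigl(b(u)+ub'(v)\bigr)&=\Delta v .
\end{aligned}
\end{equation}
Set
\[
S(z)=\frac1{1+e^{z/2}},\qquad \rho=-S'=\tfrac12S(1-S),\qquad\sigma=\Lambda-\tfrac12 .
\]
Then $S-\frac12=-\frac12\tanh\frac z4$ and $\int\rho=1$. Let $\bar u=S(x+\sigma t)$ and $\bar v=S(-x+\sigma t)$. The two equations decouple for planar functions. Hence the $1$-shock $(\bar u,0)$, the $2$-shock $(0,\bar v)$ and the composite $(\bar u,\bar v)$ are exact solutions.

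We now place rescaled copies of \eqref{model} in one system. Take $F$ with $F'(u)=u-1$ for $|u|\le\frac14$, $F''>0$, $-\frac32<F'<-\frac12$, and bounded higher derivatives. Take $\Psi_0\in C_c^\infty((-1,2)^2)$ equal to $ub(v)+vb(u)$ on $[-\frac12,\frac32]^2$. For $k\ge2$ let $\beta_k=8^{-k}$, $U_k=(2\beta_k,2\beta_k)$ and $0<\gamma_k\le\beta_k^k$. Define
\[
f_1(u,v)=(F(u),-F(v)),\qquad f_2=\nabla\Psi,\qquad\Psi(U)=\sum_{k\ge2}\gamma_k\beta_k^3\,\Psi_0\Bigl(\frac{U-U_k}{\beta_k}\Bigr).
\]
The series converges in $C^\infty$ and its terms have disjoint supports. Both fluxes are gradients, so $|U|^2/2$ is an entropy. The substitution
\begin{equation}\label{scale}
U=U_k+\beta_k\,(u,v)(\beta_k^2t,\beta_kx,\beta_ky)
\end{equation}
turns this system into \eqref{model} with $\Lambda=\Lambda_k:=\beta_k^{-1}-2$ and $\gamma=\gamma_k$, as long as $(u,v)\in[-\frac12,\frac32]^2$.

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{sec3}
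\subsection{The main estimates}
The linearization of \eqref{sys} at $\ut$ is
\[
\mathcal L\phi=\phi_t+\sum_j\p_j\bigl((A_j(\ut)-\mathsf C_j)\phi\bigr)-\sum_{j,k}\p_j\bigl(b_{jk}(\ut)\p_k\phi\bigr),
\]
where $\mathsf C_j\phi=(b_{j1}'(\ut)\phi)\,\p_1\ut$.

\begin{prop}\label{lin}
Assume \textup{(H1)--(H3)} and \textup{(M)}, and let $\delta_0$ be small. If $\phi\in C([0,T];H^2(\R^d))$ solves $\mathcal L\phi=\operatorname{div}N$, then
\[
\|\phi\|_{L^2(0,T;H^{-2})}\le C\|\phi(0)\|_{\dot H^{-1}}+C\|N\|_{L^1(0,T;L^2)},
\]
with $C$ independent of $T,\ell,\delta_1,\delta_n$. The same holds for planar functions, with norms on $\R$.
\end{prop}

\begin{prop}\label{unst}
For each large $\Lambda$ and all sufficiently small $\gamma>0$, there are $\ep\in(0,\frac14)$ and functions $\phi^L\in C_c^\infty(\R^d;\R^2)$, tending to $0$ in $\fB$ as $L\to\infty$, with the following property. For large $L$, no solution of \eqref{model} with data $(\bar u,\bar v)(0)+\phi^L$ satisfies $\dd((u,v)(t))\le\ep$ for all $t\ge0$.
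\end{prop}

\begin{prop}\label{single}
For each $\Lambda\ge2$ and all sufficiently small $\gamma>0$, the shocks $(\bar u,0)$ and $(0,\bar v)$ of \eqref{model} are asymptotically stable in the sense of Theorem \ref{thmB}\textup{(a)}.
\end{prop}

\subsection{Global existence and time-asymptotic behavior}
We prove Theorem \ref{thmA}. On an interval $[0,T]$ let
\[
[U]=\|U-\ut\|_{L^\infty W^{1,\infty}}+\|U-\ut\|_{L^2W^{1,\infty}} .
\]
Let $U,U'$ be two solutions as in Lemma \ref{damp}(ii). By Taylor's formula, $\mathcal LD=\operatorname{div}N$ with
\[
|N|\le C\bigl(\|U-\ut\|_{W^{1,\infty}}+\|U'-\ut\|_{W^{1,\infty}}\bigr)(|D|+|\nabla D|).
\]
Thus $\|N\|_{L^1L^2}\le C([U]+[U'])\|D\|_{L^2H^1}$. If $[U]+[U']$ is below a fixed constant, Proposition \ref{lin} and Lemma \ref{damp} give
\begin{equation}\label{diff}
\|D\|_{L^\infty H^s}+\|D\|_{L^2H^s}\le C\|D(0)\|_{H^s}+C\|D(0)\|_{\dot H^{-1}} .
\end{equation}
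For planar $U$ and $U'=\ut$, \eqref{Ebound} gives the same estimate on $\R$ with $C\ee$ added.

Apply this first to the planar solution $U^p$ with data $\ut(0)$. We get $[U^p]\le C\ee$, and Lemma \ref{damp}(i) gives $\|U^p-U_*\|_{H^m_{ul}}\le C(\delta_0+\ee)$. For small $\delta_0,\ep_0$ these bounds improve the two smallness assumptions that were used. By continuity, $U^p$ is global and satisfies them for all time.

Now let $\phi=U-U^p$, and let $D_h(t,x)=U(t,x+he_2)-U(t,x)$, where $e_2$ is the second coordinate vector. Translation in $x_2$ preserves both \eqref{sys} and $[U]$, so \eqref{diff} applies to $D_h$. Since $d\ge2$,
\[
\|D_h(0)\|_{\dot H^{-1}}^2\le C\|\phi_0\|^2+C\|\phi_0\|_{L^1}^2\int_{|\xi|\le1}\frac{\min(1,h^2\xi_2^2)}{|\xi|^2}\,d\xi\le C\ep^2\log(2+|h|).
\]
Let $M_j\phi=2^{-j}\int_0^{2^j}\phi(\cdot+he_2)\,dh$. Then $M_j\phi\to0$ as $j\to\infty$, and
\[
M_0\phi-\phi=\int_0^1D_h\,dh,\qquad M_{j+1}\phi-M_j\phi=\tfrac12M_jD_{2^j}.
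\]
The Cauchy--Schwarz inequality in $x_2$ and Sobolev's inequality in the other variables yield
\[
\|\phi\|_{W^{1,\infty}}\le C\int_0^1\|D_h\|_{H^s}\,dh+C\sum_{j\ge0}2^{-j/2}\|D_{2^j}\|_{H^s}.
\]
Because $\sum2^{-j/2}(1+j)^{1/2}<\infty$, \eqref{diff} gives $[U]\le C\ep$. Together with Lemma \ref{damp}(i), this closes the continuity argument as before. Finally, $t\mapsto\|U-\ut\|_{L^\infty}$ is Lipschitz and square integrable, so it tends to zero. \qed

\subsection{Generic failure of convergence}
We prove Theorem \ref{thmB}. For large $k$, choose $\gamma_k$ in Section \ref{example} so small that Propositions \ref{unst} and \ref{single} apply with $\Lambda=\Lambda_k$. Fix such a $k$ and use the variables \eqref{scale}, which change $\dd$ and the norm of $\fB$ only by bounded factors. Part (a) is Proposition \ref{single}.

The fluxes have bounded derivatives. Hence all solutions are global, and on bounded time intervals they depend continuously in $W^{1,\infty}$ on $\phi_0\in\fB$. The sets
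\[
\mathcal C_j=\{\phi_0\in\fB:\ \dd(U(t))\le\ep\text{ for all }t\ge j\}
\]
are therefore closed. By Baire's theorem it suffices to show that they have empty interior.

Let $U^L$ be the solution with perturbation $\phi^L$. By Proposition \ref{unst}, $\dd(U^L(t_L))>\ep$ at some time $t_L$. By continuous dependence, $t_L\ge j$ for large $L$. Given $\phi_0\in\fB$, consider the perturbation $\phi_0(\cdot+Re_2)+\phi^L$. As $R\to\infty$, its first term stays bounded in $W^{1,\infty}$ and tends to zero in $W^{1,\infty}$ on every set $\{|y|\le R_0\}$. By Duhamel's formula in the sup norm with weight $e^{-\langle y\rangle}$, the solution at time $t_L$ tends to $U^L(t_L)$ in $W^{1,\infty}$ on those sets. So its distance $\dd$ exceeds $\ep$ for large $R$. Translating back, $\phi_0+\phi^L(\cdot-Re_2)\notin\mathcal C_j$. This function lies at distance $\|\phi^L\|_\fB$ from $\phi_0$, which proves (b). \qed

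\section{Energy estimate for the adjoint equation}\label{sec4}
We prove Proposition \ref{lin}. The planar case is obtained by dropping all $y$-derivatives. Coefficients are evaluated at $\ut$, each $\rho_i$ is evaluated at $z_i$, and in this section $\rho=\rho_1+\rho_n\le C\delta_0^2$.

For $G\in C_c^\infty$, let $Z$ solve
\begin{equation}\label{adj}
-Z_t=\cA Z+\cB Z+G,\qquad Z(T)=0,
\end{equation}
where $\cA=\sum A_j^T\p_j$ and $\cB Z=\sum\p_k(b_{jk}^T\p_jZ)-\sum\mathsf C_j^T\p_jZ$. The matrices $HA_j^T=A_jH$ are symmetric, and
\begin{equation}\label{HB}
H\cB Z=\sum\p_k(B_{jk}^T\p_jZ)+\sum\Gamma_j\p_jZ^\II,
\end{equation}
where now the $\Gamma_j$ and their derivatives are $O(\rho)$. So \eqref{adj} is a linear symmetric hyperbolic--parabolic system in backward time, and $Z$ belongs to every Sobolev space. Since
\[
\int_0^T\!\!\int\phi\cdot G=\int\phi(0)\cdot Z(0)-\int_0^T\!\!\int N:\nabla Z,
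\]
it is enough to prove
\begin{equation}\label{goal}
\sup_t\|\nabla Z\|\le C\|G\|_{L^2H^2}.
\end{equation}

\subsection{Use of the convexity condition}
For $i\in\{1,n\}$, let $l_i$ be the multiple of $\eta''_*r_i$ with $H_*l_i\cdot l_i=1$. It is an eigenvector of $A_{1*}^T$. Decompose vectors as $p=p^il_i+p^{\perp i}$, orthogonally for $H_*$. Set
\[
Y=\cA Z,\qquad N_i^2=|\nabla Z^{\perp i}|^2+|Y^{\perp i}|^2 .
\]
We have $(A_{1*}^Tl_i)^{\perp i}=0$, and therefore
\[
Y^{\perp i}=\sum_{j\ge2}(A_{j*}^Tl_i)^{\perp i}\,\p_jZ^i+O\bigl(|\nabla Z^{\perp i}|+\delta_0|\nabla Z|\bigr).
\]
Since $A_j^T\eta''=\eta''A_j$, condition (M) says exactly that the vectors $(A_{j*}^Tl_i)^{\perp i}$, $j\ge2$, are linearly independent. This gives the pointwise bounds
\begin{equation}\label{key}
|\nabla_yZ|\le CN_i+C\delta_0|\nabla Z|,\qquad|\nabla Z|\le C\bigl(|\p_1Z^i|+N_i\bigr).
\end{equation}

\subsection{First derivatives}
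Let $\theta\le1\le K$ be constants with $K\delta_0$ small. Below, $c$ and $C$ do not depend on them. Define
\begin{gather*}
a=1+K\int_{-\infty}^{x_1}(\rho_1-\rho_n),\qquad \cG=\int\rho|\nabla Z|^2,\\
\cE_1=\frac12\int a\Bigl(\sum_jH\p_jZ\cdot\p_jZ+\theta HY\cdot Y\Bigr).
\end{gather*}
Note that $a=1+O(K\delta_0)$. Let $P$ be one of the operators $\p_j$ or $\cA$, and let $p=PZ$. Then $-p_t=\cA p+g_p+P(\cB Z+G)$, where
\[
g_{\p_1Z}=\sum_j(\p_1A_j^T)\p_jZ,\qquad g_{\p_jZ}=0\quad(j\ge2),\qquad g_Y=-\sum_j(\p_tA_j^T)\p_jZ .
\]
Integration by parts gives
\begin{equation}\label{idp}
\begin{aligned}
-\frac{d}{dt}\,\frac12\int aHp\cdot p={}&-\frac12\int H(a_t+\p_1a\,A_1^T)p\cdot p\\
&+\int a\Bigl[Hp\cdot g_p-\frac12\bigl(H_t+\p_1(HA_1^T)\bigr)p\cdot p\Bigr]\\
&+\int aHp\cdot P(\cB Z+G).
\end{aligned}
\end{equation}

\noindent\textbf{Weight terms.}
We have $a_t+\p_1a\,A_1^T=K\rho_1(A_1^T-\sigma_1)+K\rho_n(\sigma_n-A_1^T)$. Both eigenvalues are simple and extreme. So the first term on the right of \eqref{idp} is at most
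\[
-K\sum_i\int\rho_i\bigl(c|p^{\perp i}|^2-C\delta_0|p|^2\bigr).
\]

\noindent\textbf{Compression terms.}
The second integrand is bounded by $C\rho|\nabla_yZ|^2$ for $p=\p_jZ$ with $j\ge2$, and by $C\rho|\nabla Z|^2$ for $p=Y$. Let $p=\p_1Z$, and let a dot denote the derivative at $U_*$ in the direction $r_i$. By \eqref{prof}, the $i$-shock contributes $\rho_i$ times
\[
\tfrac12H_*\dot A_1^Tp\cdot p-\tfrac12\dot H(A_{1*}^T-\lambda_i)p\cdot p+O\bigl(|p||\nabla_yZ|+K\delta_0|\nabla Z|^2\bigr).
\]
At $p=l_i$ the displayed quadratic form equals $\frac12\lambda_i'\cdot r_i<0$. The expression is thus at most
\[
-c|\p_1Z^i|^2+C|\p_1Z^{\perp i}|^2+C|\nabla_yZ|^2+CK\delta_0|\nabla Z|^2.
\]
By \eqref{key}, the weight and compression terms contribute to $-\cE_1'$ at most
\[
\sum_i\int\rho_i\Bigl(-c|\p_1Z^i|^2-(cK\theta-C)N_i^2+C(\theta+K\delta_0)|\nabla Z|^2\Bigr)\le-c\,\cG,
\]
provided $\theta$ is small, $K\theta$ is large and $K\delta_0$ is small.

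\noindent\textbf{Viscous terms.}
In the last term of \eqref{idp} we integrate $P$ by parts and use \eqref{HB}. After summing over $P=\p_j$, the leading part is
\[
-\int\Delta Z\cdot\sum B_{jk*}^T\p_j\p_kZ\le-c\|\nabla^2Z^\II\|^2,
\]
by Plancherel's theorem and (H2). The leading part for $P=\cA$ contributes $O(\theta)\|\nabla^2Z\|^2$. In the remaining terms we use $\rho|\nabla Z||\nabla^2Z|\le C\delta_0(|\nabla^2Z|^2+\rho|\nabla Z|^2)$. Altogether,
\begin{equation}\label{E1}
-\cE_1'+c\|\nabla^2Z^\II\|^2+c\,\cG\le C(\theta+K\delta_0)\|\nabla^2Z\|^2+C\|G\|\bigl(\|\nabla^2Z\|+\cG^{1/2}\bigr).
\end{equation}

\subsection{Second derivatives}
Let $\cE_2=\frac12\sum\int H\p_j\p_kZ\cdot\p_j\p_kZ$. Multiply \eqref{adj} by $H$ and differentiate twice. Each commutator carries a factor $O(\rho)$, and by \eqref{HB} the only third derivatives in the commutators are those of $Z^\II$. Hence
\begin{equation}\label{E2}
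-\cE_2'+c\|\nabla^3Z^\II\|^2\le C\delta_0\bigl(\|\nabla^2Z\|^2+\cG\bigr)+C\|G\|_{H^2}\|\nabla^2Z\| .
\end{equation}
Applying \eqref{kaw} to the functions $\p_jZ$ gives, for small $\delta_0$,
\begin{equation}\label{E3}
\frac d{dt}\sum_j\cK(\p_jZ)+c\|\nabla^2Z\|^2\le C\bigl(\|\nabla^2Z^\II\|_{H^1}^2+\delta_0\cG+\|G\|_{H^1}^2\bigr).
\end{equation}
For a small fixed $\kappa>0$, the functional $\cE=\cE_1+\cE_2-\kappa\sum\cK(\p_jZ)$ is equivalent to $\|\nabla Z\|_{H^1}^2$. Choose $\theta\ll\kappa$, then $K$, then $\delta_0$. Adding \eqref{E1}, \eqref{E2} and $\kappa$ times \eqref{E3}, we find
\[
-\cE'+c\kappa\|\nabla^2Z\|^2+c\,\cG\le C_\kappa\|G\|_{H^2}^2 .
\]
Since $\cE(T)=0$, this proves \eqref{goal}. \qed

\section{Proof of Proposition \ref{unst}}\label{sec5}
\subsection{Setting}
Write $\check g(x,y)=g(-x,y)$, and set
\[
q=1+4\sigma,\qquad N=d+2,\qquad T=L^2,\qquad a_0=L^{-d}.
\]
Let $h(\tau,y)$ be a nonzero real solution of $h_\tau+\Delta_yh=0$ such that the Fourier transform of $h(0,\cdot)$ lies in $C_c^\infty(\R^{d-1}\setminus\{0\})$. It is a Schwartz function of $y$ with mean zero for every $\tau$. Choose $\beta\in C_c^\infty(\R^{d-1})$ with $\int\beta\,\p^Nh(0,\cdot)\ne0$, and a nonzero $\alpha\in C_c^\infty((-1,-\frac12))$ with $\alpha\ge0$. Define
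\[
\varphi^L=\frac{a_0}T\,\alpha\Bigl(\frac xT\Bigr)\beta\Bigl(\frac yL\Bigr),\qquad\phi^L=(\varphi^L,\check\varphi^L).
\]
Then $\|\phi^L\|_\fB\le C(L^{-1}+L^{(1-d)/2})\to0$. The expected $L^2$ size of the front after $k$ crossings is
\[
\mathsf A_k=(\gamma L)^k\mathsf A_0,\qquad\mathsf A_0=a_0L^{(d-1)/2}\simeq T^{1/2}\|\varphi^L\| .
\]

We argue by contradiction and assume that $\dd((u,v)(t))\le\ep$ for all $t$. Constants may depend on $\Lambda$ and $d$, but not on $\gamma,\ep,L$. We write $o(1)$ for a quantity that can be made uniformly small by taking $\ep$ small and then $L$ large. In particular we assume $\gamma L\ge1$. The perturbation is a Schwartz function at each time, which justifies the integrations below.

By uniqueness, $v=\check u$. By parabolic regularity, all derivatives of $u$ are bounded. Interpolation then shows that $\nabla_yu$ and $\nabla^2_yu$ are $o(1)$, and that $u(t,\cdot,y)$ is $o(1)$-close in $C^2$ to a translate of $S$. The equation gives $u_t-\sigma u_x=o(1)$. We measure the position of the front and the strength of its emission by
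\[
\Xi(t,y)=\int\bigl(b(u)-b(\bar u)\bigr)dx,\qquad Q(t)=\|\p b(u)\|^2 .
\]
If $u$ were $S(x+\sigma t-X)$, then $\Xi$ would equal $X$. Hence $|u-S(x+\sigma t-\Xi)|\le C\ep$. Also $\Xi(0)=0$, $\nabla\Xi=o(1)$ and $\Xi_t=\int b'(u)(u_t-\sigma u_x)\,dx=o(1)$.

\begin{lemm}\label{early}
There is $\tau_{-1}\in(0,1]$, depending only on $b$, such that
\[
\int_0^{\tau_{-1}T}Q\,dt\le Ce^{-T/8}\mathsf A_0^2 .
\]
\end{lemm}
\begin{proof}
The function $\varphi=u-\bar u$ solves
\[
\varphi_t+\p_x\bigl((\bar u-\Lambda)\varphi+\tfrac12\varphi^2\bigr)-\Delta\varphi=-\gamma\p R,\qquad|R|\le C_b(|\varphi|+|\check\varphi|).
\]
Let $\Omega=(1+e^{-(x+\sigma t+T/4)})^{-1}$. For $t\le T$, both $R$ and $b'(u)$ are supported in $|x|\le\sigma t+T/4$, where $\Omega$ and $\check\Omega$ lie in $[\frac12,1]$. Multiply the equation by $\Omega\varphi$. We have $|\Omega_x|,|\Omega_{xx}|\le\Omega$, and $\Lambda$ enters only through $\sigma-\Lambda=-\frac12$. Therefore
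\[
\frac d{dt}\int\Omega\varphi^2+\int\Omega|\nabla\varphi|^2\le C_1\int\Omega\varphi^2,
\]
where $C_1\ge1$ depends only on $b$. Initially $\int\Omega\varphi^2\le e^{-T/4}\|\varphi^L\|^2$. Since $Q\le C\int\Omega|\nabla\varphi|^2$, we may take $\tau_{-1}=1/(8C_1)$.
\end{proof}

We take $\Lambda$ so large that $q\tau_{-1}>4$, and set $\tau_k=(3+\frac1{k+1})q^k$ for $0\le k\le N$. Then
\begin{equation}\label{taus}
3q^k<\tau_k\quad(-1\le k\le N),\qquad\tau_k<q\tau_{k-1}\quad(0\le k\le N).
\end{equation}

\subsection{Construction of the weight and the shift}
Fix $k\in\{0,\dots,N\}$ and work on $0\le t\le\tau_kT$. The weight and the shift will depend on $k$, whereas $\Xi$ and $Q$ do not. By \eqref{taus} there are $\nu>0$ and $r_-,r_+$ with
\[
(\tfrac12+\nu)\tau_k<r_-<r_+<(\tfrac q2+\nu)\tau_{k-1}.
\]
Let $P$ be smooth and nonincreasing, with $P=1$ on $(-\infty,r_-]$ and $P=0$ on $[r_+,\infty)$. For a shift $X(t,y)$ put
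\[
z=x+\sigma t-X,\qquad\check z=-x+\sigma t-X,\qquad w=u-S(z).
\]
With a small absolute constant $\mu\le\frac18$, define
\begin{gather*}
\chi(z)=\frac T{T+\cosh\mu z},\qquad\omega(z)=\chi(z)\cosh\mu z=T(1-\chi(z)),\\
p=\frac1T+P\Bigl(\frac{x+(\Lambda+\nu)t}T\Bigr),\qquad W=\omega(z)\,e^{-\mu\tanh\check z}\,p .
\end{gather*}
The factor $\omega$ gives weight about $T$ to waves on their way to the front. The factor $p$ removes this weight from waves that cannot arrive before time $\tau_kT$. We have
\[
\omega'/\omega=\mu\chi\tanh\mu z,\qquad|\chi'|+|\chi''|\le C\chi\omega/T,\qquad\int\chi\omega\,dz\le CT .
\]

We determine $X$ for each $(t,y)$ by the condition
\begin{equation}\label{orth}
\int W\,S'(z)\,w\,dx=0 .
\end{equation}
At $X=\Xi$ the left side is $O(\ep)$. Its derivative in $X$ is $\int WS'^2\,dx+O(\ep+|X-\Xi|)$, and the first term is bounded below. The implicit function theorem gives a smooth solution with $|X-\Xi|\le C\ep$. Differentiating \eqref{orth} in the variables $(t,x+\sigma t,y)$, we get
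\begin{equation}\label{smallX}
w,\ X_t,\ \nabla X,\ \nabla^2X=o(1),\qquad|X|\le o(1)(1+t).
\end{equation}

Fix $z_0$ such that $b'(u)$ and $b(u)-b(S(z))$ vanish for $|z|\ge z_0$. Observe that
\begin{equation}\label{geom}
x+(\Lambda+\nu)t=(\tfrac12+\nu)t+z+X=(\tfrac q2+\nu)t-\check z-X .
\end{equation}
By the first identity, $P<1$ forces $z\ge cT$. There $\omega\ge T/2$ and $\chi$ is exponentially small. Where $P=1$ we have $W\simeq\omega$. It follows that
\begin{equation}\label{Wprop}
c\le W\le C\omega,\qquad\int\frac\chi W\,dx\le C,\qquad\int\frac{\chi\omega^2}{T^2W}\,dx\le\frac CT .
\end{equation}
By the second identity, $P=0$ on $\{|\check z|\le z_0\}$ once $t\ge\tau_{k-1}T$. Thus
\begin{equation}\label{emit}
W+T\chi^2\le C\varpi(t)\quad\text{on }\{|\check z|\le z_0\},\qquad\varpi(t)=\begin{cases}T,&t\le\tau_{k-1}T,\\1,&t>\tau_{k-1}T.\end{cases}
\end{equation}

\subsection{Upper bound}
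Let $\ff=W^{1/2}w$ and
\[
\cD_0=\int W\bigl(|\nabla w|^2+(\chi+\sech^2\check z)w^2\bigr),\qquad\cD=\cD_0+\|\nabla X\|^2 .
\]
Note that $Q+\|\Xi-X\|^2\le C\cD$.

\begin{lemm}\label{upper}
If $\gamma$ and $\ep$ are small and $L$ is large, then for $0\le k\le N$,
\[
\sup_{t\le\tau_kT}\bigl(\|\ff\|^2+\|X\|^2\bigr)+\int_0^{\tau_kT}(\cD+Q)\,dt\le C\mathsf A_k^2 .
\]
\end{lemm}
\begin{proof}
With $S=S(z)$, the equation for $w$ is
\begin{multline}\label{weq}
w_t+\p_x\bigl((S-\Lambda)w+\tfrac12w^2\bigr)-\Delta w\\
=(X_t-\Delta X)S'+|\nabla X|^2S''-\gamma\p\bigl(\check ub'(u)\bigr)-\gamma\p b(\check u).
\end{multline}

\noindent\textbf{Weighted energy.}
Let $\mathcal R$ be the right side of \eqref{weq} and let $\lambda=S-\Lambda+\frac23w$. Multiplying by $Ww$ gives
\begin{equation}\label{wid}
\frac12\frac d{dt}\|\ff\|^2+\|\nabla\ff\|^2-\frac12\int\rho\ff^2=\int\Bigl(\frac{W_t+\lambda W_x}{2W}+\frac{|\nabla W|^2}{4W^2}\Bigr)\ff^2+\int Ww\mathcal R .
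\end{equation}
We use the inequality $\int_0^1|g-\int_0^1g|^2\,dr\le\frac12\int_0^1r(1-r)|g'|^2\,dr$ of Kang--Vasseur \cite{KV}. With $r=S(z)$ it reads
\[
\int\rho\ff^2\,dx\le\int\ff_x^2\,dx+\Bigl(\int\rho\ff\,dx\Bigr)^2 .
\]
Since $P'^2\le CP$, we have $p_x^2/p^2\le C/T$, and so $|\p_x\log W|\le3\mu$. By \eqref{orth},
\[
\Bigl|\int\rho\ff\,dx\Bigr|=\Bigl|\int\rho\Bigl(1-\frac{W^{1/2}}{W^{1/2}|_{z=0}}\Bigr)\ff\,dx\Bigr|\le C\mu\Bigl(\int\rho\ff^2\,dx\Bigr)^{1/2},
\]
with an absolute constant $C$. Fix $\mu$ so that $C\mu\le\frac12$. Then $\int\rho\ff^2\le\frac43\|\ff_x\|^2$, whence
\[
\|\nabla\ff\|^2-\frac12\int\rho\ff^2\ge\frac16\|\nabla\ff\|^2+\frac18\int\rho\ff^2 .
\]
The three factors of $W$ contribute to $(W_t+\lambda W_x)/2W$, in order,
\[
-\frac\mu4\chi\tanh(\mu z)\tanh\frac z4+o(1)\chi,\qquad-\frac\mu2\bigl(\sigma+\Lambda-S+o(1)\bigr)\sech^2\check z,
\]
and $(\nu+S+\frac23w)P'/(2Tp)\le0$. Moreover
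\[
\frac{|\nabla W|^2}{4W^2}\le\mu^2\chi\tanh^2\mu z+\mu^2\sech^2\check z+\frac CT .
\]
As $\mu\le\frac18$, the bracket in \eqref{wid} is at most
\[
-\frac\mu8\chi\tanh^2\mu z-c\sech^2\check z+o(1)\chi+\frac CT .
\]
Since $\rho+\chi\tanh^2\mu z\ge c\chi$, the favorable terms control $c\cD_0$, up to $C\|\ff\|^2/T$.

We turn to the four terms of $\mathcal R$. The first contributes nothing, by \eqref{orth}. The second contributes $o(1)\cD$. The third is supported in $|z|\le z_0$ and is bounded by $C\gamma(|\nabla X|+|\nabla w|+|\nabla\check w|)$, so it contributes at most $C\gamma\cD$. The fourth is supported in $|\check z|\le z_0$, and by \eqref{emit} it contributes at most $C\gamma(\varpi Q\cD_0)^{1/2}$. Thus
\begin{equation}\label{west}
\frac d{dt}\|\ff\|^2+c\cD_0\le\frac CT\|\ff\|^2+(C\gamma+o(1))\cD+C\gamma^2\varpi Q .
\end{equation}

\noindent\textbf{Mass near the front.}
Let $c_T=\int\chi\rho\,dz=1+O(1/T)$ and $M=c_TX+\int\chi w\,dx$. By \eqref{Wprop},
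\begin{equation}\label{XM}
\|X\|\le C(\|M\|+\|\ff\|),\qquad\cD\le C(\cD_0+\|\nabla M\|^2).
\end{equation}
Multiply \eqref{weq} by $\chi(z)$ and integrate in $x$. The term with $S''$ vanishes by parity. Writing $\check u=S(\check z)+\check w$, we get
\[
M_t-\Delta M=R_1+R_2-\gamma\p\!\int\chi\check wb'(u)\,dx-\gamma\int\chi\,\p b(\check u)\,dx .
\]
Here $R_1$ collects the terms in which a derivative falls on $\chi(z)$. By \eqref{smallX},
\[
|R_1|\le\frac CT\int\chi\omega\bigl(|w|+|\nabla w|\bigr)dx+\frac CT|\nabla X|,
\]
so $\|R_1\|^2\le C\cD/T$ by \eqref{Wprop}. The other remainder is $R_2=-\gamma\int\chi\,\p(S(\check z)b'(u))\,dx$. On its support $\check z\ge t-C$, so $\|R_2\|^2\le Ce^{-t}\cD$. Also $\|\int\chi\check wb'(u)\,dx\|^2\le C\cD_0$. Multiplying by $M$ and using \eqref{emit}, we obtain for every $\kappa>0$
\begin{equation}\label{Mest}
\frac d{dt}\|M\|^2+\|\nabla M\|^2\le(\kappa+C\gamma^2)\cD+C_\kappa\Bigl(\frac1T+e^{-t}\Bigr)\|M\|^2+C\gamma^2\varpi Q .
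\end{equation}

\noindent\textbf{Induction.}
Let $\cE=\|\ff\|^2+\|M\|^2$. For small $\kappa$ and $\gamma$, \eqref{west}--\eqref{Mest} give
\[
\cE'+c\cD\le C\Bigl(\frac1T+e^{-t}\Bigr)\cE+C\gamma^2\varpi Q .
\]
For $t>\tau_{k-1}T$ the last term is absorbed by $c\cD$. At $t=0$, \eqref{orth} gives $|X|\le Ca_0e^{-cT}|\beta(y/L)|$, and hence $\cE(0)\le C\mathsf A_0^2$. By Gronwall's inequality,
\[
\sup_{t\le\tau_kT}\cE+\int_0^{\tau_kT}\cD\,dt\le C\mathsf A_0^2+C\gamma^2L^2\int_0^{\tau_{k-1}T}Q\,dt .
\]
The lemma follows by induction on $k$, starting from Lemma \ref{early}.
\end{proof}

\subsection{Lower bound}
Choose a smooth $g_N$ on $[0,\infty)$ that is positive on $[0,3q^N)$ and zero afterwards. Define recursively
\[
G_k(\tau)=\int_\tau^\infty g_k,\qquad g_{k-1}(\tau)=G_k(q\tau),\qquad h_k=\p^{N-k}h .
\]
Then $g_k$ and $G_k$ are positive exactly on $[0,3q^k)$. Set
\[
J_k=\frac1T\iint\Xi(t,y)\,g_k\Bigl(\frac tT\Bigr)h_k\Bigl(\frac tT,\frac yL\Bigr)dy\,dt,\qquad I_k=\mathsf A_kL^{(d-1)/2},
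\]
and
\[
c_*=\int G_0(2|r|)\alpha(r)\,dr\int\beta\,h_0(0,\cdot)\,dy\neq0 .
\]
The next lemma is a weak form of \eqref{panto}.

\begin{lemm}\label{lower}
For $0\le k\le N$ we have $J_k/I_k=c_*+O(\gamma)+o(1)$.
\end{lemm}
\begin{proof}
Let $\psi(z)=8\log\cosh\frac z4$. This function is even and nonnegative, equals $2|z|+O(1)$, and satisfies
\begin{equation}\label{psi}
1+(S-\tfrac12)\psi'+\psi''=\tfrac32\sech^2\tfrac z4 .
\end{equation}
Thus $t+\psi(z)$ is roughly the time at which a wave reaches the front. Using the shift of stage $k$, we test \eqref{weq} with
\[
\zeta=G_k\Bigl(\frac{t+\psi(z)}T\Bigr)h_k\Bigl(\frac tT,\frac yL\Bigr).
\]
On the support of $\zeta$ we have $t+2|z|\le3q^kT+C$. By \eqref{geom}, $P=1$ there, so $W\simeq\omega$. As $\int_{|z|\le CT}\omega^{-1}\,dz\le C$, it follows that
\begin{equation}\label{wL1}
\int_{\operatorname{supp}\zeta}|w|\,dx\le C\Bigl(\int\ff^2\,dx\Bigr)^{1/2}.
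\end{equation}
The functions $h_k$ and $\nabla h_k$, evaluated at $(t/T,y/L)$, have norms $O(L^{(d-1)/2})$ in $L^2_y$. We now estimate each term with Lemma \ref{upper}.

\noindent\textbf{The left side of \eqref{weq}.}
By \eqref{psi}, \eqref{smallX} and the equation for $h_k$,
\[
\bigl|\zeta_t+(S-\Lambda+\tfrac12w)\zeta_x+\Delta\zeta\bigr|\le\frac CT\bigl(\sech^2\tfrac z4+o(1)\bigr)\bigl(|h_k|+|\nabla h_k|\bigr).
\]
Paired with $w$, the localized part is $O(T^{-1/2})I_k$ by the bound on $\int\cD\,dt$. The other part is $o(1)I_k$ by \eqref{wL1}. So the left side contributes $-\int\zeta(0)w(0)+o(1)I_k$. A change of variables shows that $\int\zeta(0)w(0)=(c_*+o(1))I_0$ if $k=0$. If $k\ge1$, this integral is $O(I_0)=o(1)I_k$.

\noindent\textbf{Shift terms.}
By parity, $\int\zeta S''\,dx=0$. Also $\int\zeta S'\,dx=-\tilde G(t/T)h_k$, where
\[
\tilde G(\tau)=\int G_k\bigl(\tau+\psi(z)/T\bigr)\rho(z)\,dz
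\]
differs from $G_k$ by $O(1/T)$ in $C^1$. After integration by parts in $t$ and $y$, the shift terms contribute
\[
\frac1T\iint X\,\tilde G'h_k+o(1)I_k=-J_k+o(1)I_k .
\]
Here we used $\|\Xi-X\|^2\le C\cD$ to replace $X$ by $\Xi$.

\noindent\textbf{Coupling inside the front.}
Split $\check ub'(u)=\check wb'(u)+S(\check z)b'(u)$. For the first part we move $\p$ onto $\zeta$, which gains a factor $1/L$. The Cauchy--Schwarz inequality in time costs $T^{1/2}=L$, so the result is $O(\gamma)I_k$. The second part is also $O(\gamma)I_k$, because $\|\p(S(\check z)b'(u))\|^2\le Ce^{-t}\cD$.

\noindent\textbf{Emission by the other front.}
On $\{|\check z|\le z_0\}$ we have $z=2\sigma t+O(1+|X|)$, and hence $t+\psi(z)=qt+o(1)T$. By \eqref{taus}, only times $t\le\tau_{k-1}T$ contribute to $-\gamma\int\zeta\,\p b(\check u)$. For $k=0$ this term is $o(1)I_0$ by Lemma \ref{early}. For $k\ge1$, replacing $\zeta$ by $G_k(qt/T)h_k$ costs at most
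\[
o(1)\,\gamma T^{1/2}\Bigl(\int_0^{\tau_{k-1}T}Q\,dt\Bigr)^{1/2}L^{(d-1)/2}=o(1)I_k .
\]
Since $\int\p b(\check u)\,dx=\p\Xi$, what remains is
\[
-\gamma\iint g_{k-1}\Bigl(\frac tT\Bigr)h_k\Bigl(\frac tT,\frac yL\Bigr)\p\Xi\,dy\,dt=\gamma LJ_{k-1}.
\]

Collecting the terms, we get $J_0=(c_*+O(\gamma)+o(1))I_0$ and
\[
J_k=\gamma LJ_{k-1}+(O(\gamma)+o(1))I_k\qquad(1\le k\le N).
\]
As $I_k=\gamma LI_{k-1}$, the lemma follows.
\end{proof}

\subsection{Conclusion}
Take $\gamma$ small, then $\ep$ small, then $L$ large. Lemma \ref{lower} gives
\[
|J_N|\ge\tfrac12|c_*|I_N=\tfrac12|c_*|\gamma^NL^{d+1}.
\]
On the other hand, $h_N$ has mean zero and $|\Xi(t,y)-\Xi(t,0)|\le|y|$, so $|J_N|\le CL^d$. These bounds are incompatible for large $L$. \qed

\section{Appendix}
\subsection{Proof of Proposition \ref{single}}
We adapt Goodman's argument for scalar fronts \cite{Go2}. By symmetry it suffices to treat $(\bar u,0)$. Use the coordinate $\xi=x+\sigma t$ and set
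\[
X=\int(u-S(\xi))\,d\xi,\qquad w=u-S(\xi-X),\qquad\Phi=\int_{-\infty}^\xi w .
\]
Then $\int w\,d\xi=0$. By Hardy's inequality, the $H^m$ norms of $X,\Phi,v$ at $t=0$ are $O(\|\phi_0\|_\fB)$.

Suppose that $X,\Phi,w,v$ are bounded by a small $\ep$ on a time interval. Then $b(v)=b'(v)=0$, and $b'(u)$ and $b(u)-b(S(\xi-X))$ are supported in a fixed interval $\xi\in I$. Write $S=S(\xi-X)$, $\mathsf m=\int vb'(u)\,d\xi$ and $R=(S-1)\mathsf m+\int_{-\infty}^\xi vb'(u)$. The system becomes
\begin{align*}
X_t-\Delta X&=-\gamma\p\mathsf m,\\
\Phi_t+(S-\tfrac12)\Phi_\xi-\Delta\Phi&=-\tfrac12w^2+\bigl(|\nabla X|^2-\gamma\mathsf m\,\p X\bigr)S'-\gamma\p R,\\
v_t+\p_\xi\bigl((\Lambda+\sigma)v-\tfrac12v^2\bigr)-\Delta v&=\gamma b'(S)S'\p X-\gamma\p\bigl(b(u)-b(S)\bigr).
\end{align*}
Here $|\mathsf m|+e^{|\xi|/2}|R|\le C\|v\|_{L^2(I)}$. Multiply the three equations by $X$, $\Phi$ and $(2-\tanh\frac\xi4)v$, and integrate by parts in the terms with $\p\mathsf m$, $\p R$ and $\p(b(u)-b(S))$. The transport term for $\Phi$ has a favorable sign because $S'<0$. The decreasing weight for $v$ yields $c\int v^2\sech^2\frac\xi4$. So the left sides control
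\[
\cD=\|\nabla X\|^2+\|\nabla\Phi\|^2+\|\nabla v\|^2+\int v^2\sech^2\tfrac\xi4 .
\]
Since $w=\Phi_\xi$ and $|\Phi|\le\ep$, the right sides are at most $C(\ep+\gamma)\cD$. For small $\ep$ and $\gamma$ we conclude that
\begin{equation}\label{good}
\sup_t\bigl(\|X\|^2+\|\Phi\|^2+\|v\|^2\bigr)+\int\cD\,dt\le C\|\phi_0\|_\fB^2 .
\end{equation}

Parabolic regularity, applied in turn to $(u,v)$, $X$ and $\Phi$, shows that their gradients are bounded and uniformly H\"older continuous in space and time. Interpolating with \eqref{good}, we bound $X,\Phi,v$, and then $w=\Phi_\xi$, in $L^\infty$ by a positive power of $\|\phi_0\|_\fB$. For small data this improves the assumed bound, so the estimates hold for all time. The gradients of $X,\Phi,v$ are square integrable in space-time and uniformly continuous, so they tend uniformly to zero. In view of the $L^2$ bound in \eqref{good}, so do $X$ and $v$. Hence $(u,v)-(\bar u,0)\to0$ uniformly. \qed

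\end{document}
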